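\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Invariant measures for the zero-range process]{Invariant Measures for the Zero-Range Process on Arbitrary Graphs: Beyond Recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
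We classify the invariant measures of attractive zero-range processes with Lipschitz, possibly site-dependent rates on a countable set, for every jump kernel without positive recurrent states. The classification of Andjel \cite{And82} covers recurrent kernels and nearest-neighbour walks on $\Z$. Ours requires no recurrence, symmetry or translation invariance. For bounded rates, every invariant measure is a unique mixture of the product measures indexed by the solutions of the traffic equation. For unbounded rates, the same holds for every invariant measure whose long-run jump rate is finite at each site. In particular, for the translation-invariant model on $\Z^d$ with bounded rates, all invariant measures are translation invariant, in every dimension and for every drift. We also exclude time-periodic states and show that the mixtures of product measures attract the dynamics. The proof uses a weighted $L^1$ super-contraction estimate, resembling that of Popat and Wu \cite{PW25}, for a system without boundary. The dissipation comes instead from collisions of two second class particles that follow the same route.
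\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the stationary states of the zero-range process, the Markov process with generator
\begin{equation}\label{eq:gen}
Lf(\eta)=\sum_{x,y\in S}g_x(\eta(x))\,p(x,y)\,\big(f(\eta-e_x+e_y)-f(\eta)\big).
\end{equation}
Here $S$ is a countable set, $\eta(x)\in\N=\{0,1,\dots\}$ is the number of particles at $x$, and $e_x$ is a single particle at $x$. A site $x$ holding $k$ particles emits one at rate $g_x(k)$, and the stochastic matrix $p$ chooses its destination. The rates are non-decreasing and Lipschitz. They include the classical choice
\begin{equation}\label{eq:queue}
g_x(k)=\one_{\{k\ge1\}},
\end{equation}
for which \eqref{eq:gen} is an infinite Jackson network of single-server queues.

The model was introduced by Spitzer \cite{Spi70} and constructed in infinite volume by Liggett \cite{Lig73} and Andjel \cite{And82}. Each admissible solution of the traffic equation $\varphi p=\varphi$ gives an invariant product measure $\nu_\varphi$. The basic question of the ergodic theory of \eqref{eq:gen} is whether there are invariant measures other than their mixtures.

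The closest earlier result is that of Andjel \cite{And82}. He described all invariant measures of the attractive process when $p$ is recurrent, and when $p$ is a nearest-neighbour walk on $\Z$ and the rate is bounded. Sethuraman \cite{Set01} proved under mild conditions that the product measures are extremal, and noted that a full description of the extreme points was not available. As far as we know, the transient case has remained open outside one-dimensional models and independent particles. This includes the rates \eqref{eq:queue} with the simple random walk on $\Z^3$, or with a biased walk on $\Z^2$.

We solve this problem for all transient kernels. For bounded rates the solution is unconditional. For unbounded rates we assume in general that the long-run jump rates are finite, which is weaker than a finite expected number of particles at each site.

\subsection{Main results}

There are two main results: a classification of the invariant measures, and a statement on the long-time behaviour from other initial laws. The assumptions are listed in Section~\ref{sec:asm}. They say that $0\le g_x(k+1)-g_x(k)\le K$ and that $p$ has no invariant probability vector. The semigroup $(P_t)_{t\geq0}$ acts on a state space $\Omega\subset\N^S$ which contains those of \cite{And82}, see Definition~\ref{def:space}.

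Let $g_x(\infty)=\sup_k g_x(k)$. If $0\le\varphi(x)<g_x(\infty)$ for all $x$, let $\nu_\varphi$ be the product measure with marginals
\[
\nu_\varphi(\eta(x)=k)\ \propto\ \frac{\varphi(x)^k}{g_x(1)\cdots g_x(k)},\qquad k\in\N .
\]
The admissible solutions of the traffic equation form the set
\[
\cH=\Big\{\varphi:\ 0\le\varphi(x)<g_x(\infty)\ \text{ and }\ \sum_y\varphi(y)p(y,x)=\varphi(x)\ \text{ for all }x\in S\Big\}.
\]
We say that a probability measure $\mu$ on $\Omega$ has \emph{finite throughput} if the process started from $\mu$ satisfies, almost surely,
\begin{equation}\label{eq:throughput}
\limsup_{T\to\infty}\frac1T\int_0^Tg_x(\eta_t(x))\,dt<\infty\qquad\text{for every }x\in S .
\end{equation}

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{asm:g} and~\ref{asm:p} hold. Then $\nu_\varphi$ is an extremal invariant measure for every $\varphi\in\cH$. Every invariant measure $\mu$ with finite throughput has the form
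\begin{equation}\label{eq:mixture}
\mu=\int_{\cH}\nu_\varphi\,\Theta(d\varphi)
\end{equation}
for a unique probability measure $\Theta$ on $\cH$. In particular, if each $g_x$ is bounded, the extremal invariant measures are exactly the measures $\nu_\varphi$, $\varphi\in\cH$.
\end{theorem}

Let $\operatorname{dist}$ be a bounded metric for weak convergence of probability measures on $\N^S$.

\begin{theorem}\label{thm:attract}
Let Assumptions~\ref{asm:g} and~\ref{asm:p} hold, and let $\mu$ be a probability measure on $\Omega$.

(i) If $\mu$ has finite throughput and $\mu P_\tau=\mu$ for some $\tau>0$, then $\mu$ is invariant.

(ii) Suppose that $(\mu P_t)_{t\ge0}$ is tight, and that $\sup_t\E_\mu g_x(\eta_t(x))\le\psi(x)$ for a finite function $\psi$ with $\psi p\le\psi$. Let $\mathcal M_\psi$ be the set of mixtures \eqref{eq:mixture} with $\int\varphi\,\Theta(d\varphi)\le\psi$. Then
\[
\lim_{T\to\infty}\frac1T\int_0^T\operatorname{dist}(\mu P_t,\mathcal M_\psi)\,dt=0 .
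\]
\end{theorem}

Every mixture \eqref{eq:mixture} has finite throughput. So Theorem~\ref{thm:main} leaves just one question: whether, for unbounded rates, an ergodic stationary process can have an infinite mean jump rate. Proposition~\ref{prop:harnack} excludes this for uniformly increasing rates and the simple random walk. We do not know the answer in general.

Theorem~\ref{thm:main} reduces the classification to the potential theory of a single random walk. On the lattice this gives the following statement, where $\nu_c$ is the product measure with $\varphi\equiv c$.

\begin{corollary}[Liouville property]\label{cor:lattice}
Let $S=\Z^d$ with $d\ge1$, and let $g_x=g$ satisfy Assumption~\ref{asm:g}. Suppose that $p(x,y)=p(0,y-x)$ and that the support of $p(0,\cdot)$ generates the group $\Z^d$. Let $\mathcal M$ be the set of mixtures of the measures $\nu_c$, $0\le c<g(\infty)$.

(i) If $g$ is bounded, then $\Omega=\N^{\Z^d}$ and $\mathcal M$ is the set of all invariant measures.

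(ii) If $p(0,\cdot)$ has mean zero, then $\mathcal M$ is the set of invariant measures with finite throughput. If $p$ is the simple random walk and $\inf_k(g(k+1)-g(k))>0$, it is the set of all invariant measures.

(iii) For every bounded configuration $\eta$, we have $T^{-1}\int_0^T\operatorname{dist}(\delta_\eta P_t,\mathcal M)\,dt\to0$.
\end{corollary}

\subsection{Key ideas and technical comments}

Our main estimate has an analogue in the work of Popat and Wu \cite{PW25} on the Dean--Kawasaki equation, the continuum counterpart of \eqref{eq:gen}. They test the $L^1$-contraction of two solutions against a strictly superharmonic weight. This produces a negative term, and with it a decay estimate uniform in the initial data. They point out that the method needs a Dirichlet boundary, since otherwise no admissible weight exists. The same obstruction appears here: if $\varphi\in\cH$, then
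\begin{equation}\label{eq:obstruction}
\sum_x\varphi(x)\,(w-pw)(x)=0\qquad\text{for every $\varphi$-summable weight }w .
\end{equation}

{\bf The super-contraction property.}
We compare two copies of the process that initially differ by one jump. Their discrepancies are two second class particles, and we send both along the same route. They leave the $n$-th site of the route at the endpoints of a time interval $I_n$, and they cancel when this interval becomes empty. Thus $|I_n|=0$ acts as an absorbing boundary. The chance of surviving one more step is at most $1-e^{-K|I_n|}$.

An exact identity shows that the total length of the intervals attached to a site $x$ equals the expected number of jumps from $x$ in the original process. If many pairs survive, most of their intervals are therefore short, and a fixed fraction of them is absorbed. This supplies the negative term.

{\bf Construction of the weight function.}
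For a site $o$ we use $w=\sum_n(1-\eps)^np^n(\cdot,o)$. It is summable against every $\varphi\in\cH$, and it fails to be superharmonic only by $\eps\,pw$. The absorption term compensates for this defect, up to an error of relative size $1/\log(1/\eps)$. No geometric property of $p$ is used.

{\bf Classification.}
Let $A_x\mu$ be the measure obtained by biasing $\mu$ with $g_x$ and removing a particle from $x$. The super-contraction shows that $A_x$ asymptotically commutes with $P_t$. Hence $A_x\mu$ is invariant whenever $\mu$ is invariant with finite mean rates. If $\mu$ is ergodic, one missing particle cannot change its time averages, so $A_x\mu$ is a multiple of $\mu$. This property characterises the product measures.

\subsection{Comments on the literature}

\

{\bf Invariant measures of conservative systems.}
Complete classifications on general state spaces are known for the symmetric exclusion process, through self-duality \cite[Chapter VIII]{Lig85}. Independent particles were treated by Liggett \cite{Lig78}. Without duality, the main tool is the coupling method of \cite{Lig76}, which needs translation invariance of the measure or control of the discrepancies arriving from infinity. Bramson and Liggett \cite{BL05} discuss the resulting difficulties in dimension $d\ge2$. For the zero-range process, translation-invariant stationary measures are described in \cite{And82,AAJ21}. Andjel, Ferrari, Guiol and Landim \cite{AFGL00} classified all invariant measures of the totally asymmetric one-dimensional model with site-dependent rates. For the role of invariant measures in hydrodynamics, see \cite{KL99,Set26}.

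{\bf Queueing networks.}
For an infinite series of exponential queues, the problem is closely tied to the uniqueness and attractivity of Poisson fixed points, proved by Anantharam \cite{Ana93} and by Mountford and Prabhakar \cite{MP95}. In a finite network, the invariance of $A_x\mu$ is the arrival theorem \cite{LR80}, which is usually deduced from the product form. We argue in the opposite direction. Operators that add and remove a customer are a classical device, see Massey \cite{Mas84}. The characterisation of $\nu_\varphi$ through $A_x$ is the analogue of Mecke's characterisation of the Poisson process \cite{Mec67}. Our interval representation resembles the duality between the one-dimensional voter model and coalescing walks \cite[Chapter V]{Lig85}.

{\bf Weighted $L^1$ estimates.}
The method of \cite{PW25} builds on Dareiotis, Gess and Tsatsoulis \cite{DGT20} for porous media equations, and on Dong, Zhang and Zhang \cite{DZZ23} for conservation laws. Resolvent weights with a fixed parameter already occur in the construction of the process in \cite{And82}.

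\subsection{Structure of the paper}
Section~\ref{sec:prelim} constructs the process and computes the evolution of $A_x\mu$. The super-contraction estimate is proved in Section~\ref{sec:super}, and the main results in Section~\ref{sec:erg}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $p$ is a stochastic matrix with $p(x,x)=0$. For functions $u,w$ on $S$ we write
\[
(up)(x)=\sum_yu(y)p(y,x),\qquad (pw)(x)=\sum_yp(x,y)w(y),\qquad \langle u,w\rangle=\sum_xu(x)w(x).
\]
We call $\psi:S\to[0,\infty)$ \emph{excessive} if $\psi p\le\psi$. The matrix exponential is denoted by $e^{tp}$. We set
\[
a_x(k)=g_x(k+1)-g_x(k),
\]
and abbreviate $g_x(\eta)=g_x(\eta(x))$ and $a_x(\eta)=a_x(\eta(x))$. For a measure $m$ we write $m(f)=\int f\,dm$ and $\|m\|=\sup_{|f|\le1}|m(f)|$. The \emph{removal operator} $A_x$ acts on measures by
\[
(A_xm)(f)=\int g_x(\eta)f(\eta-e_x)\,m(d\eta),
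\]
where the integrand is zero if $\eta(x)=0$. The total mass of $A_xm$ is $m(g_x)$.

\subsection{Setup and removal formula}
In this subsection and in Section~\ref{sec:super} we use only Assumption~\ref{asm:g}, namely $g_x(0)=0<g_x(1)$ and $0\le a_x\le K$.

\begin{lemma}\label{lem:mecke}
Let $\varphi:S\to[0,\infty)$. A probability measure $\mu$ on $\N^S$ satisfies $A_x\mu=\varphi(x)\mu$ for all $x$ if and only if $\varphi(x)<g_x(\infty)$ for all $x$ and $\mu=\nu_\varphi$.
\end{lemma}

\begin{proof}
The condition says that the marginal $\mu_\Lambda$ on each finite set $\Lambda$ satisfies
\[
g_x(\xi(x)+1)\,\mu_\Lambda(\xi+e_x)=\varphi(x)\,\mu_\Lambda(\xi),\qquad x\in\Lambda,\ \xi\in\N^\Lambda .
\]
Equivalently, $\mu_\Lambda(\xi)$ is proportional to $\prod_{x\in\Lambda}\varphi(x)^{\xi(x)}/(g_x(1)\cdots g_x(\xi(x)))$. As $g_x$ is non-decreasing, these weights are summable exactly when $\varphi(x)<g_x(\infty)$ on $\Lambda$.
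\end{proof}

\begin{definition}[State space]\label{def:space}
Let $\Omega$ be the set of all $\eta\in\N^S$ such that
\[
\sum_yg_y(\eta)\,e^{tp}(y,x)<\infty\qquad\text{for all }t>0\text{ and }x\in S .
\]
\end{definition}

This Borel set is stable under adding or removing a particle. It carries every measure $\mu$ with $\mu(g_x)\le\psi(x)$ for an excessive $\psi$, because $\psi e^{tp}\le e^t\psi$. The state spaces of \cite{And82} have the form $\{\langle\eta,\alpha\rangle<\infty\}$ with $\alpha>0$ and $p\alpha\le M\alpha$. They are contained in $\Omega$, because $e^{tp}(y,x)\alpha(x)\le e^{Mt}\alpha(y)$.

We use the standard monotone construction. Take independent Poisson point processes $\mathcal N_{xy}$ on $(0,\infty)^2$ with intensities $p(x,y)\,dt\,du$. At a point $(t,u)$ of $\mathcal N_{xy}$, a particle moves from $x$ to $y$ if $u\le g_x(\eta_{t-})$. With $n$ particles the total rate is at most $Kn$, so the evolution is well defined. It preserves the coordinatewise order, and a point used by a smaller configuration is also used by a larger one.

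For an arbitrary initial configuration $\eta$, define $\eta_t$ as the supremum of the evolutions of all finite configurations below $\eta$. This flow is continuous along increasing sequences of initial data. It therefore inherits the cocycle property, and hence the Markov property, from the finite systems.

Given a trajectory $(\xi_t)_{t\ge0}$, define recursively
\begin{equation}\label{eq:H}
H_{y_0}(t)=e^{-\int_0^ta_{y_0}(\xi_r)dr},\qquad
H_{y_0\dots y_n}(t)=\int_0^tH_{y_0\dots y_{n-1}}(s)\,a_{y_n}(\xi_s)\,e^{-\int_s^ta_{y_n}(\xi_r)dr}\,ds,
\end{equation}
and
\begin{equation}\label{eq:G}
G_t(y,x)=\sum_{n\ge0}\ \sum_{y=y_0,y_1,\dots,y_n=x}p(y_0,y_1)\cdots p(y_{n-1},y_n)\,H_{y_0\dots y_n}(t).
\end{equation}
Since $0\le H_{y_0\dots y_n}(t)\le(Kt)^n/n!$, we have $0\le G_t\le e^{Ktp}$. The series \eqref{eq:G} is the Duhamel expansion of the solution $h_t=G_t(y,\cdot)\in\ell^1(S)$ of
\begin{equation}\label{eq:linear}
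\partial_th_t(x)=a_x(\xi_t)\,(h_tp-h_t)(x),\qquad h_0=\one_{\{y\}} .
\end{equation}

\begin{proposition}[Well-posedness and removal formula]\label{prop:removal}
Let $\eta\in\Omega$. The number of jumps into and out of any site in a bounded time interval has finite expectation. The process follows the jump rule above, and $\eta_t\in\Omega$ almost surely for each $t$. Moreover, for every probability measure $\mu$ on $\Omega$ and every measurable $f\ge0$,
\begin{equation}\label{eq:removal}
A_x(\mu P_t)(f)=\sum_y\int\E_\xi\big[G_t(y,x)f(\xi_t)\big]\,(A_y\mu)(d\xi),
\end{equation}
where $(\xi_t)$ is the zero-range process started from $\xi$.
\end{proposition}

\begin{proof}
By linearity it suffices to treat $\mu=\delta_\eta$.

\textbf{Step 1: Finite configurations.}
Suppose that $\eta$ has $n\ge1$ particles. Let $C_x$ be the push-forward of measures under $\xi\mapsto\xi+e_x$. The forward equation is $\partial_t(\mu P_t)=L^*(\mu P_t)$, where
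\[
L^*=\sum_{y,z}p(y,z)\,(C_z-C_y)A_y .
\]
The operators $A_x$ commute with each other, and $A_x$ commutes with $C_z$ for $z\ne x$. The operators $A_xC_x$ and $C_xA_x$ are multiplication by $g_x(\xi(x)+1)$ and by $g_x(\xi(x))$. Their difference is multiplication by $a_x$. Hence $m_t^x=A_x(\mu P_t)$ solves
\begin{equation}\label{eq:system}
\partial_tm^x_t=L^*m^x_t+a_x\Big(\sum_yp(y,x)\,m_t^y-m_t^x\Big).
\end{equation}
The operator on the right is bounded on $\ell^1(S\times\Omega_{n-1})$, where $\Omega_{n-1}$ is the countable set of configurations with $n-1$ particles.

The process $G_t(y,x)$ is adapted and absolutely continuous, and $\sum_xG_t(y,x)\le e^{Kt}$. By \eqref{eq:linear} and the product rule, the right-hand side of \eqref{eq:removal} is another $\ell^1$ solution of \eqref{eq:system} with the same initial value. This proves \eqref{eq:removal}. Taking $f=1$ gives
\begin{equation}\label{eq:apriori}
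\E_\eta\, g_x(\eta_t)\le\sum_yg_y(\eta)\,e^{Ktp}(y,x).
\end{equation}

\textbf{Step 2: Passage to the limit.}
Let finite configurations $\eta^j$ increase to $\eta\in\Omega$. By \eqref{eq:apriori} and $e^{tp}p\le e^{(t+1)p}$, the expected number of jumps into and out of $x$ during $[0,T]$ is bounded uniformly in $j$. The set of Poisson points used for these jumps increases with $j$, so almost surely it is eventually constant. Thus $\eta^j_t(x)=\eta_t(x)$ on $[0,T]$ for all large $j$. The jump rule and \eqref{eq:apriori} pass to the limit, and \eqref{eq:apriori} implies $\eta_t\in\Omega$ almost surely.

The same stabilisation holds for $\eta^j-e_y\uparrow\eta-e_y$ when $\eta(y)\geq1$. Each function in \eqref{eq:H} depends on finitely many sites, and the series in \eqref{eq:removal} and \eqref{eq:G} are dominated termwise by the expansion of the right-hand side of \eqref{eq:apriori}. Dominated convergence gives \eqref{eq:removal} for bounded cylinder functions $f$. Both sides are finite measures in $f$, so the identity holds for all $f\ge0$.
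\end{proof}

We also use the ergodic decomposition for a measurable Markov semigroup on a standard Borel space \cite{Dyn78}. Every invariant probability measure is a mixture of extremal ones, and an invariant measure is extremal if and only if its stationary process is ergodic. By the ergodic theorem, an invariant measure has finite throughput exactly when almost all of its ergodic components $\mu$ satisfy $\mu(g_x)<\infty$ for all $x$.

\subsection{Assumptions}\label{sec:asm}

\begin{assumption}[Attractive Lipschitz rates]\label{asm:g}
There is $K<\infty$ such that $g_x(0)=0<g_x(1)$ and $0\le g_x(k+1)-g_x(k)\le K$ for all $x\in S$ and $k\in\N$.
\end{assumption}

\begin{assumption}[No positive recurrent state]\label{asm:p}
The only summable function $u\ge0$ with $up=u$ is $u=0$.
\end{assumption}

\begin{remark}
Assumption~\ref{asm:p} holds for all transient and null recurrent kernels, and it does not require irreducibility. It cannot be dropped. If $g_x=g$ and $p$ has an invariant probability vector, then a single particle has a stationary law, which is not of the form \eqref{eq:mixture}. That case is covered by \cite{And82}.
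\end{remark}

\section{Super-contraction and choice of weight function}\label{sec:super}

\subsection{Informal computation}
This subsection is motivation only, and the proofs do not rely on it. Let $\eta$ and $\zeta$ be two copies of the process driven by the same Poisson points. Discrepancies leave $x$ at rate $|g_x(\eta)-g_x(\zeta)|$, move according to $p$, and cancel when opposite signs meet. Formally,
\[
\frac{d}{dt}\E\langle|\eta_t-\zeta_t|,w\rangle=-\E\big\langle|g(\eta_t)-g(\zeta_t)|,\,w-pw\big\rangle-(\text{weighted rate of cancellation}).
\]
The first term on the right is the discrete form of the weight term of \cite{PW25}. Let $N_T$ be the flux of discrepancies up to time $T$. Integration in time gives
\[
\langle N_T,w-pw\rangle+(\text{weighted number of cancellations})\le(\text{initial weighted distance}).
\]

By \eqref{eq:obstruction}, we cannot make the first term positive while keeping the right-hand side finite. Suppose, however, that a fraction $\eps$ of all jumps of discrepancies led to a cancellation. Then $w-pw$ would be replaced by $w-(1-\eps)pw$, and this can be made equal to $\one_{\{o\}}$ with a summable weight.

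For two unrelated copies there is no evident reason for such a bound, since the two signs may occupy separate regions of space-time. We therefore take the pairs $\zeta_0=\eta_0-e_y+e_z$, each with weight $g_y(\eta_0)p(y,z)$. Both copies then consist of a common background, started from $\eta_0-e_y$, and one second class particle. The removal formula bounds the average delay between these two particles, and this forces cancellations.

\subsection{Rigorous proof of super-contraction}

\begin{proposition}[Choice of weight function]\label{prop:weight}
For $o\in S$ and $\eps\in(0,1)$, the weight $w=\sum_{n\ge0}(1-\eps)^np^n(\cdot,o)$ satisfies
\[
w-pw=\one_{\{o\}}-\eps\,pw,\qquad \langle\psi,pw\rangle\le\langle\psi,w\rangle\le\frac{\psi(o)}{\eps}\quad\text{for every excessive }\psi .
\]
\end{proposition}

\begin{proof}
We have $w=\one_{\{o\}}+(1-\eps)pw$, and $\psi p^n\le\psi$ for all $n$.
\end{proof}

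\begin{definition}[The doubled process]\label{def:doubled}
For $\xi\in\Omega$ and $y\in S$, let $\mathbf P_{\xi,y}$ be the joint law of the following objects.
\begin{enumerate}
\item The background $(\xi_t)_{t\ge0}$ is the zero-range process started from $\xi$.
\item The route $(Y_n)_{n\ge0}$ is an independent Markov chain with kernel $p$ and $Y_0=y$.
\item Given the background and the route, the clocks $(\Pi_n)_{n\ge0}$ are independent Poisson processes on $(0,\infty)$ with intensities $a_{Y_n}(\xi_t)\,dt$.
\end{enumerate}
Set $I_0=\{t\ge0:\Pi_0\cap(0,t]=\emptyset\}$ and, for $n\ge1$,
\[
I_n=\big\{t\ge0:\ \Pi_n\cap(0,t]\ne\emptyset\ \text{ and }\ \max(\Pi_n\cap(0,t])\in I_{n-1}\big\}.
\]
For a probability measure $\mu$ on $\Omega$, define the $\sigma$-finite measure
\[
\M=\sum_y\int\mathbf P_{\xi,y}\,(A_y\mu)(d\xi).
\]
We write $\M[F;E]$ for the integral of $F$ over the event $E$.
\end{definition}

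The last point of $\Pi_n$ up to time $t$ is non-decreasing in $t$. By induction, each $I_n$ is therefore an interval, possibly empty or unbounded.

\begin{lemma}[Interval representation]\label{lem:interval}
For $s,t\ge0$, $x\in S$ and measurable $f\ge0$,
\begin{equation}\label{eq:interval}
A_x(\mu P_t)(P_sf)=\sum_{n\ge0}\M\big[f(\xi_{t+s});\ Y_n=x,\ t\in I_n\big].
\end{equation}
\end{lemma}

\begin{proof}
Condition on the background and the route. The last point of $\Pi_n$ in $(0,t]$ has the defective density $r\mapsto a_{Y_n}(\xi_r)\exp(-\int_r^ta_{Y_n}(\xi_v)\,dv)$, and it is independent of $I_{n-1}$. Comparing with \eqref{eq:H}, we see by induction that the conditional probability of $\{t\in I_n\}$ is $H_{Y_0\dots Y_n}(t)$. After averaging over the route, the right-hand side of \eqref{eq:interval} becomes
\[
\sum_y\int\E_\xi\big[G_t(y,x)f(\xi_{t+s})\big]\,(A_y\mu)(d\xi).
\]
Since $G_t$ depends only on $(\xi_r)_{r\le t}$, the Markov property replaces $f(\xi_{t+s})$ by $P_sf(\xi_t)$. Now apply \eqref{eq:removal}.
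\end{proof}

For $T>0$ let $r_n$ be the length of $I_n\cap[0,T)$. The flux of surviving pairs and the dissipation are defined by
\[
N_T(x)=\sum_{n\ge0}\M(Y_n=x,\ r_n>0),\qquad D_T(x)=\sum_{n\ge0}\M\big[e^{-Kr_n};\ Y_n=x,\ r_n>0\big].
\]

\begin{theorem}[Weighted super-contraction]\label{thm:super}
Let Assumption~\ref{asm:g} hold. Suppose that $\varphi_t(x):=\E_\mu g_x(\eta_t)$ satisfies $\varphi_t\le\psi$ for all $t\geq0$, with $\psi$ excessive. Then, for every $w\ge0$ with $\langle\psi,w\rangle<\infty$,
\begin{equation}\label{eq:super}
\langle N_T,w\rangle\le\langle\varphi_0,w\rangle+\langle N_T,pw\rangle-\langle D_T,pw\rangle .
\end{equation}
Moreover, for every $T>1$ and $o\in S$,
\begin{equation}\label{eq:flux}
N_T(o)\le\psi(o)\Big(\sqrt T+\frac{2KT}{\log T}\Big).
\end{equation}
\end{theorem}

\begin{proof}
We split $N_T$ into the term $n=0$ and the terms $n\ge1$.

\textbf{Initial term.}
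The term $n=0$ is at most $\M(Y_0=x)=\varphi_0(x)$.

\textbf{Transport term.}
If $r_{n+1}>0$, then $\Pi_{n+1}$ has a point in $I_n\cap[0,T)$. Given the background, the route and $\Pi_0,\dots,\Pi_n$, this has probability at most $1-e^{-Kr_n}$, because the intensity of $\Pi_{n+1}$ is at most $K$. Given the background, $Y_0,\dots,Y_n$ and $\Pi_0,\dots,\Pi_n$, the site $Y_{n+1}$ has law $p(Y_n,\cdot)$. Hence
\[
\M(Y_{n+1}=x,\ r_{n+1}>0)\le\sum_y\M\big[1-e^{-Kr_n};\ Y_n=y\big]\,p(y,x).
\]
Summing over $n$, we obtain
\begin{equation}\label{eq:pointwise}
N_T\le\varphi_0+W_Tp,\qquad\text{where}\quad W_T(y)=\sum_{n\ge0}\M\big[1-e^{-Kr_n};\ Y_n=y\big].
\end{equation}

\textbf{Length term.}
Take $f=1$ in \eqref{eq:interval} and integrate over $t\in[0,T)$. This gives
\begin{equation}\label{eq:length}
\sum_{n\ge0}\M[r_n;\ Y_n=x]=\int_0^T\varphi_t(x)\,dt\le T\psi(x).
\end{equation}
Since $1-e^{-Kr}\le Kr$, it follows that $W_T\le KT\psi$, and then $N_T\le(1+KT)\psi$ by \eqref{eq:pointwise}. In particular, all terms in \eqref{eq:super} are finite and $W_T=N_T-D_T$. Testing \eqref{eq:pointwise} against $w$ proves \eqref{eq:super}.

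\textbf{Dissipation term.}
For $\eps\in(0,1)$ and $r\ge0$,
\[
e^{-Kr}\ge\eps\Big(1-\frac{Kr}{\log(1/\eps)}\Big).
\]
Indeed, the left side is at least $\eps$ when $Kr\le\log(1/\eps)$, and otherwise the right side is negative. Together with \eqref{eq:length}, this yields
\begin{equation}\label{eq:diss}
\eps N_T-D_T\le\frac{\eps KT}{\log(1/\eps)}\,\psi .
\end{equation}

\textbf{Conclusion.}
Insert the weight of Proposition~\ref{prop:weight} into \eqref{eq:super} and use \eqref{eq:diss}:
\[
N_T(o)\le\langle\varphi_0,w\rangle+\langle\eps N_T-D_T,pw\rangle\le\psi(o)\Big(\frac1\eps+\frac{KT}{\log(1/\eps)}\Big).
\]
The choice $\eps=T^{-1/2}$ gives \eqref{eq:flux}.
\end{proof}

The bound \eqref{eq:flux} is $o(T)$, and it depends on the graph and the initial law only through $\psi$. It has the following consequence for the semigroup.

\begin{corollary}[Asymptotic commutation]\label{cor:commute}
Under the hypotheses of Theorem~\ref{thm:super}, for $x\in S$, $T>1$ and $0<s<T$,
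\[
\frac1T\int_0^{T-s}\big\|\big(A_x(\mu P_t)\big)P_s-A_x(\mu P_{t+s})\big\|\,dt\le2s\,\psi(x)\Big(\frac1{\sqrt T}+\frac{2K}{\log T}\Big).
\]
\end{corollary}

\begin{proof}
Apply \eqref{eq:interval} with the times $(t,s)$ and $(t+s,0)$. Both expressions involve $f(\xi_{t+s})$, so the norm is at most
\[
\sum_{n\ge0}\M\big[\,|\one_{I_n}(t)-\one_{I_n}(t+s)|;\ Y_n=x\big].
\]
Because $I_n$ is an interval, $\int_0^{T-s}|\one_{I_n}(t)-\one_{I_n}(t+s)|\,dt\le2s\one_{\{r_n>0\}}$. The time integral of the norm is thus at most $2sN_T(x)$, and \eqref{eq:flux} applies.
\end{proof}

\section{Classification and ergodicity}\label{sec:erg}

We first check that the mean rates of an invariant measure solve the traffic equation. No moment of $\eta(x)$ is needed.

\begin{lemma}\label{lem:traffic}
If $\mu$ is invariant and $\varphi(x)=\mu(g_x)$ is finite for all $x$, then $\varphi p=\varphi$.
\end{lemma}

\begin{proof}
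Let $J^+$ and $J^-$ count the arrivals at $x$ and the departures from $x$ during $[0,1]$. Their means are $(\varphi p)(x)\in[0,\infty]$ and $\varphi(x)<\infty$, and $J^+-J^-=\eta_1(x)-\eta_0(x)$. By stationarity, $\eta_1(x)\wedge k-\eta_0(x)\wedge k$ has mean zero. As $k\to\infty$, its positive and negative parts increase to those of $J^+-J^-$. These therefore have the same expectation, which is at most $\E J^-<\infty$. Hence $\E J^+=\E J^-$.
\end{proof}

\begin{proposition}[Arrival theorem]\label{prop:arrival}
Let Assumption~\ref{asm:g} hold. If $\mu$ is invariant and $\mu(g_x)<\infty$ for all $x$, then each measure $A_x\mu$ is invariant.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:traffic}, Corollary~\ref{cor:commute} applies with $\psi(x)=\mu(g_x)$. The integrand there is the constant $\|(A_x\mu)P_s-A_x\mu\|$. Letting $T\to\infty$ shows that it vanishes.
\end{proof}

\begin{proposition}[Identification of ergodic measures]\label{prop:ergodic}
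Let Assumptions~\ref{asm:g} and~\ref{asm:p} hold. If $\mu$ is an ergodic invariant measure and $\varphi(x)=\mu(g_x)$ is finite for all $x$, then $\varphi\in\cH$ and $\mu=\nu_\varphi$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:mecke} and~\ref{lem:traffic}, it suffices to prove $A_x\mu=\varphi(x)\mu$ for every $x$. This is trivial if $\varphi(x)=0$. Otherwise $\mu'=A_x\mu/\varphi(x)$ is an invariant probability measure by Proposition~\ref{prop:arrival}, and we must show that $\mu'=\mu$.

\textbf{Step 1: A coupling with one discrepancy.}
Let $\xi_0$ have law $\mu'$ and set $\eta_0=\xi_0+e_x$. Run both processes with the same Poisson points. The finite approximations show that
\[
\xi_t\le\eta_t,\qquad\sum_y(\eta_t(y)-\xi_t(y))\le1 .
\]
The law of $\eta_0$ has density $g_x/\varphi(x)$ with respect to $\mu$. By ergodicity, for every bounded measurable $f$,
\begin{equation}\label{eq:cesaro}
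\mu(f)-\mu'(f)=\lim_{T\to\infty}\frac1T\int_0^T\E[f(\eta_t)-f(\xi_t)]\,dt .
\end{equation}
Let $E_t(y,k)=\{\xi_t(y)=k,\ \eta_t(y)=k+1\}$. Applying \eqref{eq:cesaro} to $f=\one_{\{\eta(y)>k\}}$ gives
\[
d_y(k):=\mu(\eta(y)>k)-\mu'(\eta(y)>k)=\lim_{T\to\infty}\frac1T\int_0^T\PP(E_t(y,k))\,dt .
\]
For fixed $t$ these events are disjoint. Hence $d_y(k)\ge0$ and $\sum_{y,k}d_y(k)\le1$.

\textbf{Step 2: The discrepancy carries no flux.}
Since $g_y(\eta)=\sum_ka_y(k)\one_{\{\eta(y)>k\}}$, we have
\[
u(y):=\mu(g_y)-\mu'(g_y)=\sum_ka_y(k)\,d_y(k).
\]
Thus $u\ge0$ and $\sum_yu(y)\le K$. In particular, $\mu'$ has finite mean rates. Lemma~\ref{lem:traffic}, applied to $\mu$ and $\mu'$, gives $up=u$. Assumption~\ref{asm:p} now forces $u=0$. As $a_y(0)=g_y(1)>0$, we conclude that $d_y(0)=0$ for every $y$.

\textbf{Step 3: The discrepancy is not trapped.}
Let $k\ge1$ and suppose that $d_y(k-1)=0$. The coupled process moves from $E(y,k)$ to $E(y,k-1)$ whenever both copies emit a particle from $y$, which happens at rate $g_y(k)>0$. Every exit from $E(y,k-1)$ involves a jump of $\eta$ into or out of $y$. The exit rate is therefore at most
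\[
R(\xi_t):=g_y(k)+K+\sum_zg_z(\xi_t)\,p(z,y).
\]
The number of entrances into $E(y,k-1)$ exceeds the number of exits by at most one. For every $b>0$, stationarity of $\xi$ then gives
\[
g_y(k)\int_0^T\PP(E_t(y,k))\,dt\le1+b\int_0^T\PP(E_t(y,k-1))\,dt+T\,\mu'\big(R\one_{\{R>b\}}\big).
\]
The function $R$ is $\mu'$-integrable by Lemma~\ref{lem:traffic}. Divide by $T$, let $T\to\infty$, and then let $b\to\infty$. This gives $d_y(k)=0$.

By induction, $d_y(k)=0$ for all $y$ and $k$. Let $f$ be the indicator of a given configuration on a finite set. Then $f(\eta_t)=f(\xi_t)$ outside finitely many of the events $E_t(y,k)$. So \eqref{eq:cesaro} gives $\mu(f)=\mu'(f)$, and hence $\mu=\mu'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: Invariance.}
Let $\varphi\in\cH$. Then $\nu_\varphi(g_x)=\varphi(x)$, so $\nu_\varphi(\Omega)=1$. Along any trajectory, $h_t=\varphi G_t$ and $h_t=\varphi$ both solve
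\[
h_t(x)=e^{-\int_0^ta_x(\xi_r)dr}\varphi(x)+\int_0^ta_x(\xi_s)\,e^{-\int_s^ta_x(\xi_r)dr}\,(h_sp)(x)\,ds,
\]
and both lie between $0$ and $e^{Kt}\varphi$. By iteration, their difference is bounded by $e^{Kt}\varphi\,(Kt)^n/n!$ for every $n$. Hence $\varphi G_t=\varphi$. Inserting $A_y\nu_\varphi=\varphi(y)\nu_\varphi$ into \eqref{eq:removal} now gives $A_x(\nu_\varphi P_t)=\varphi(x)\,\nu_\varphi P_t$. By Lemma~\ref{lem:mecke}, $\nu_\varphi P_t=\nu_\varphi$.

\textbf{Step 2: The representation.}
Let $\mu$ be invariant with finite throughput. Almost every ergodic component of $\mu$ has finite mean rates. By Proposition~\ref{prop:ergodic}, it equals $\nu_\varphi$, where $\varphi\in\cH$ is its vector of mean rates. This proves \eqref{eq:mixture}.

\textbf{Step 3: Extremality and uniqueness.}
By Step 2, the ergodic decomposition of $\nu_\varphi$ has the form $\int\nu_\chi\,\Theta(d\chi)$. Applying $A_x$ once and twice, and taking total masses, we find
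\[
\int\chi(x)\,\Theta(d\chi)=\varphi(x),\qquad\int\chi(x)^2\,\Theta(d\chi)=\varphi(x)^2 .
\]
Thus $\Theta=\delta_\varphi$, and $\nu_\varphi$ is ergodic. Consequently, in any representation \eqref{eq:mixture}, $\Theta$ is the law of the vector of time averages in \eqref{eq:throughput}. It is therefore determined by $\mu$. Finally, \eqref{eq:throughput} is automatic when each $g_x$ is bounded.
\end{proof}

Theorem~\ref{thm:main} does not require irreducibility, so it applies to infinitely many independent copies of the system. This is how we pass to non-stationary laws.

\begin{lemma}\label{lem:replica}
Let Assumptions~\ref{asm:g} and~\ref{asm:p} hold. Let $\mathcal Q$ be the law of a random probability measure $\pi$ on $\Omega$. Suppose that $\pi P_t$ has law $\mathcal Q$ for every $t$, and that $\int\pi\,\mathcal Q(d\pi)$ has finite throughput. Then $\pi$ is almost surely of the form \eqref{eq:mixture}.
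\end{lemma}

\begin{proof}
Consider the zero-range process on $S\times\N$ made of disjoint copies of $(S,p,g)$. It satisfies both assumptions. Its state space is $\Omega^\N$, and its set of admissible traffic solutions is $\cH^\N$. The measure $\hat\mu=\int\pi^{\otimes\N}\mathcal Q(d\pi)$ is invariant and has finite throughput. By Theorem~\ref{thm:main},
\[
\hat\mu=\int_{\cH^\N}\bigotimes_{i\in\N}\nu_{\varphi_i}\ \hat\Theta(d\varphi_0,d\varphi_1,\dots).
\]
Since $\hat\Theta$ is unique and $\hat\mu$ is exchangeable, $\hat\Theta$ is exchangeable. By de Finetti's theorem, it is a mixture of measures $\theta^{\otimes\N}$. Hence $\hat\mu$ is a mixture of the measures $(\int\nu_\varphi\,\theta(d\varphi))^{\otimes\N}$. The claim follows from the uniqueness of the de Finetti measure of $\hat\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attract}]
For (i), apply Lemma~\ref{lem:replica} to $\pi=\mu P_U$, with $U$ uniform on $[0,\tau]$. Then $\mu P_t$ is invariant for some $t\le\tau$, and so is $\mu=(\mu P_t)P_{\tau-t}$. We prove (ii) in two steps.

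\textbf{Step 1: Continuity of the semigroup.}
Let $\mathcal K$ be the set of probability measures $\pi$ on $\N^S$ with $\E_\pi g_x(\eta_t)\le\psi(x)$ for all $t$ and $x$. These measures are carried by $\Omega$. Write $\eta^\Lambda_t$ for the process started from $\eta_0\one_\Lambda$, with $\Lambda$ finite. The function $\eta\mapsto\E_\eta g_x(\eta_t)=\sup_\Lambda\E_\eta g_x(\eta^\Lambda_t)$ is lower semicontinuous, so $\mathcal K$ is weakly closed.

For $\pi\in\mathcal K$, set $u_t(x)=\E_\pi[g_x(\eta_t)-g_x(\eta_t^\Lambda)]\in[0,\psi(x)]$. Counting arrivals gives, for $x\in\Lambda$,
\[
\E_\pi[\eta_t(x)-\eta^\Lambda_t(x)]\le\int_0^t(u_sp)(x)\,ds .
\]
The Lipschitz bound on the rates implies $u_t\le\psi\one_{\Lambda^c}+K\int_0^tu_sp\,ds$. By iteration, $u_t\le(\psi\one_{\Lambda^c})e^{Ktp}$. Hence, for $x\in\Lambda$,
\[
\PP_\pi\big(\eta_t(x)\ne\eta_t^\Lambda(x)\big)\le t\sum_{y\notin\Lambda}\psi(y)\,(e^{Ktp}p)(y,x).
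\]
The right-hand side is the tail of a convergent series and does not depend on $\pi$. For a bounded cylinder function $f$, the map $\pi\mapsto\pi(P_tf)$ is therefore a uniform limit on $\mathcal K$ of the continuous maps $\pi\mapsto\E_\pi f(\eta_t^\Lambda)$. So $P_t$ acts continuously on $\mathcal K$.

\textbf{Step 2: Time averages.}
By tightness, the closure of $\{\mu P_t:t\ge0\}$ is a compact subset of $\mathcal K$. The measures $\mathcal Q_T=T^{-1}\int_0^T\delta_{\mu P_t}\,dt$ thus form a relatively compact family. By Step 1 and the Krylov--Bogolyubov argument, every limit point $\mathcal Q$ as $T\to\infty$ is invariant under $\pi\mapsto\pi P_t$. Its barycentre is an invariant measure with mean rates at most $\psi$. Lemma~\ref{lem:replica} shows that $\mathcal Q$ is carried by $\mathcal M_\psi$. The bounded continuous function $\operatorname{dist}(\cdot,\mathcal M_\psi)$ therefore integrates to zero against every limit point, which proves (ii).
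\end{proof}

To remove the throughput condition for the simple random walk, we use the parabolic Harnack inequality for balanced time-dependent walks of Deuschel and Guo \cite{DG22}. We need only the following special case, written with time reversed. Let $p$ be the simple random walk on $\Z^d$, and let $0<\kappa\le K$. There are $C,t_0<\infty$, depending only on $d,\kappa,K$, such that every non-negative solution of $\partial_th_t(x)=b_t(x)(h_tp-h_t)(x)$ on $(0,\infty)\times\Z^d$, with measurable $\kappa\le b\le K$, satisfies
\begin{equation}\label{eq:harnack}
h_t(x)\le Ch_{2t}(x)\qquad\text{for all }x\in\Z^d\text{ and }t\ge t_0 .
\end{equation}
This result is used only in the next proposition.

\begin{proposition}[Automatic finite throughput]\label{prop:harnack}
Let $p$ be the simple random walk on $\Z^d$, and let Assumption~\ref{asm:g} hold with $\inf_{x,k}a_x(k)>0$. Then every invariant measure has finite throughput.
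\end{proposition}

\begin{proof}
It suffices to show that $\mu(g_x)<\infty$ for ergodic $\mu$. By \eqref{eq:linear} and \eqref{eq:harnack}, we have $G_t(y,x)\le CG_{2t}(y,x)$ for $t\ge t_0$, along every trajectory. Let $f=\one_{\{\eta(x)\le k\}}$. Formula \eqref{eq:removal}, which needs no integrability, and the Markov property give
\[
(A_x\mu)(P_tf)=\sum_y\int\E_\xi\big[G_t(y,x)f(\xi_{2t})\big]\,(A_y\mu)(d\xi)\le C\,(A_x\mu)(f)\le Cg_x(k+1).
\]
The function $P_tf$ is non-increasing, so the left-hand side is at least $\E_\mu[g_x(\eta_0)f(\eta_t)]$. Averaging over $t$, the ergodic theorem and Fatou's lemma yield
\[
\mu(g_x)\,\mu(\eta(x)\le k)\le Cg_x(k+1).
\]
It remains to choose $k$ with $\mu(\eta(x)\le k)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
We use the Choquet--Deny theorem \cite{CD60}. Under our hypothesis on $p$, it states that the bounded solutions of $\varphi p=\varphi$ are constant, and that the non-negative solutions are mixtures of the exponentials $e^{\theta\cdot x}$ with $\sum_zp(0,z)e^{-\theta\cdot z}=1$. In particular, Assumption~\ref{asm:p} holds.

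If $g$ is bounded, then $\Omega=\N^{\Z^d}$ because $p$ is doubly stochastic. The elements of $\cH$ are bounded and hence constant, so (i) follows from Theorem~\ref{thm:main}.

If $p(0,\cdot)$ has mean zero, the strict Jensen inequality forces $\theta=0$. Again $\cH$ consists of constants, and (ii) follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:harnack}.

For (iii), suppose that $\eta\le M$ with $M\in\N$. The process started from the constant configuration $M$ has a translation-invariant law. Its expected numbers of arrivals and departures at a site are thus equal, and its mean occupation stays equal to $M$. By monotonicity, $\E_\eta\eta_t(x)\le M$. Hence Theorem~\ref{thm:attract}(ii) applies with $\psi\equiv KM$.

Let $\Theta$ represent an element of $\mathcal M_\psi$. For every Borel set $E\subset\cH$, the function $\int_E\varphi\,\Theta(d\varphi)$ is a bounded solution of the traffic equation, so it is constant. Therefore $\Theta$-almost every $\varphi$ is constant, and $\mathcal M_\psi\subset\mathcal M$.
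\end{proof}

\end{document}
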